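\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{routine}[1]
 {\par\medskip\hrule\smallskip\noindent\textbf{#1}\par\nobreak\noindent\ignorespaces}
 {\par\hrule\medskip}

\begin{document}
\title{\bf Packing Arborescences and Certifying $k$-Edge Connectivity\\ in Directed Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Edmonds proved in 1973 that a directed graph has $k$ edge-disjoint spanning arborescences with root $r$ exactly when at least $k$ edges enter every nonempty vertex set that avoids $r$. These arborescences are the standard certificate of directed edge connectivity. A minimum directed cut can now be found in almost-linear time, but the known exact algorithms for the arborescences lose a factor polynomial in $k$ or in the number of vertices. The known almost-linear algorithm lets $n^{o(1)}$ arborescences share an edge.

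We give a Las Vegas algorithm that finds a maximum number of edge-disjoint arborescences in a digraph with $m$ edges in $m^{1+o(1)}$ time, however large that number is. The algorithm reduces the problem to maximum flow with polylogarithmic overhead. Within the same time and for every $k$, we obtain a $k$-edge-connected spanning subgraph with at most $2k(n-1)$ edges of any $k$-edge-connected digraph on $n$ vertices. We also partition the edges of an undirected graph into the minimum number of forests in $m^{1+o(1)}$ time, improving on the $\widetilde O(m^{3/2})$ bound of Gabow and Westermann.
\end{abstract}

\section{Introduction}

A small cut shows that a directed graph is poorly connected, and a large packing of spanning trees shows that it is well connected. This paper shows that the trees can be found almost as fast as the graph can be read.

\smallskip\noindent\textbf{Problem definition and related concepts.}
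\emph{Arborescences.}
Let $G=(V,E)$ be a directed graph (digraph) with $n$ vertices, $m$ edges and a root $r\in V$. Parallel edges are allowed. An \emph{arborescence} is a spanning tree whose edges point away from $r$. A \emph{packing} is a family of edge-disjoint arborescences. More generally, a family of arborescences has \emph{congestion} $C$ if no edge lies in more than $C$ of them. We call $G$ \emph{$k$-rooted} if at least $k$ edges enter every nonempty subset of $V\setminus\{r\}$. By Edmonds' theorem~\cite{Edm73}, this is equivalent to the existence of a packing of size $k$. Our problem is to construct that packing.

\emph{$k$-edge connectivity and certificates.}
A digraph is \emph{$k$-edge-connected} if it stays strongly connected after any $k-1$ edges are deleted. Equivalently, both the digraph and its reverse are $k$-rooted. A packing of size $k$ in each of the two is a proof of $k$-edge connectivity that can be checked in linear time. The union of the two packings is a \emph{sparse certificate}: a $k$-edge-connected spanning subgraph with at most $2k(n-1)$ edges.

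\emph{Undirected graphs.}
The \emph{arboricity} of an undirected graph is the least number of forests into which its edges can be partitioned. Nash-Williams~\cite{NW64} showed that $k$ forests suffice exactly when every nonempty vertex set $X$ spans at most $k(|X|-1)$ edges.

\smallskip\noindent\textbf{Our results.}
Given $G$, $r$ and any $k$, we find either $k$ edge-disjoint arborescences or a cut showing that they do not exist. The output is always correct, and the running time is $m^{1+o(1)}$ with high probability (Theorem~\ref{th:main}). More precisely, we solve unit-capacity maximum flow problems with $O(m\log^5 m)$ edges in total and spend $O(m\log^7 m)$ further time. On a simple digraph with $k=\Theta(n)$, for example, this takes $n^{2+o(1)}$ time, where the bound for Gabow's algorithm~\cite{Gab95} is $O(n^4)$.

The same $m^{1+o(1)}$ bound follows for a maximum packing, for a sparse certificate, and for edge-disjoint paths between $k$ prescribed pairs of vertices in a $k$-edge-connected digraph (Corollary~\ref{cor:cert}). It also follows for an optimal partition of an undirected graph into forests (Theorem~\ref{th:arb}). One of our subroutines, combined with Gabow's connectivity algorithm, gives a deterministic packing algorithm that runs in $O(km\log n+kn\log^2 n)$ time and needs no fast maximum flow (Corollary~\ref{cor:det}). All results concern graphs without edge capacities or costs.

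\smallskip\noindent\textbf{Related work.}
\emph{Undirected graphs.}
Nagamochi and Ibaraki~\cite{NI92} compute sparse certificates of undirected graphs in linear time for all $k$. Gabow and Westermann~\cite{GW92} compute an optimal partition into forests in $\widetilde O(m^{3/2})$ time. Later algorithms for finding $k$ forests of maximum total size take $\widetilde O(m+(kn)^{3/2})$ time~\cite{BMNT23,Qua24}, or almost-linear time when $k$ is constant~\cite{AK24}. Cen et al.~\cite{CFLLP25} reduce the computation of the \emph{value} of the arboricity to directed minimum cut.

\emph{Cuts and $k$-connected subgraphs in digraphs.}
Gabow~\cite{Gab95} tests $k$-edge connectivity and finds a sparse certificate in $O(km\log n)$ time. Chechik, Hansen, Italiano, Loitzenbauer and Parotsidis~\cite{CHILP17} combine this test with local searches to compute the maximal $k$-edge-connected subgraphs in $O(m^{3/2}\log n)$ time for constant $k$. Forster et al.~\cite{FNSYY20} made the dependence on $k$ polynomial. The gap between directed and undirected connectivity algorithms stressed in~\cite{CHILP17} is our starting point. For a single minimum cut that gap has recently been closed. After almost-linear approximation algorithms~\cite{JLSW26,Mos26,Qua26}, Fleischmann, Li, Saranurak and Wang~\cite{FLSW26} gave an exact $m^{1+o(1)}$ time algorithm, even for weighted digraphs. Thus the cut in Theorem~\ref{th:main} is already obtainable in this time. Our contribution is the packing.

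\emph{Arborescences in digraphs.}
Lov\'asz's proof of Edmonds' theorem~\cite{Lov76} is algorithmic, and Tong and Lawler~\cite{TL83} obtained a bound of $O(k^2mn)$. The case $k=2$ takes linear time~\cite{Tar76,GT85}. Gabow~\cite{Gab95} obtained $O(km\log n+k^2n^2)$, and Bhalgat et al.~\cite{BHKP08} obtained $\widetilde O(m\cdot\mathrm{poly}(k))$. Gabow and Manu~\cite{GM98} treat capacitated graphs, and Zhou~\cite{Zho26} recently solved the minimum-cost version in $\widetilde O(km+k^4n)$ time. Closest to our result is that of Jiang, Long, Saranurak and Wang~\cite{JLSW26}, who find $k$ arborescences with congestion $n^{o(1)}$ in $m^{1+o(1)}$ time.

\smallskip\noindent\textbf{Key Ideas.}
A gadget lets us assume that all vertices except the root have in-degree exactly $k$. By Edmonds' matroid characterization, which underlies~\cite{Gab95}, such a digraph is $k$-rooted exactly when the edges not incident to the root split into $k$ \emph{undirected} forests. Our first step turns any such forests into arborescences in near-linear time. We remove the vertices one at a time by splitting off, and then put them back. This route to Edmonds' theorem is classical~\cite{Mad82,Fra11}, and splitting off is also used in~\cite{BHKP08}. The expensive part is to find a splitting that preserves connectivity. We show that the forests provide one after only $O(k)$ edge exchanges, without any search for augmenting paths.

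It remains to find the forests. Suppose we have them for the graph without a set $T$ of terminals. We send a maximum flow to $T$, reverse it, and apply the first step to the residual graph. This deals with all edges outside the sink side of a minimum cut. Inside the sink side we recurse on the two halves of $T$. Localizing a computation by splitting the terminals is familiar from isolating cuts~\cite{LP20} and from Quanrud's algorithm for directed cuts~\cite{Qua26}. Here the recursion has to carry forests along.

The recursion is fast if sets with few incoming edges are small. To arrange this, we postpone a few vertices that together meet all large sets with few incoming edges. Uniform sampling fails in a digraph, because a typical vertex may have almost no outgoing edges. We first split off such vertices, after which a weighted random sample works.

That splitting needs forests itself, but arborescences with small congestion are good enough. So we obtain a procedure that turns a congested family into a packing. Finally, we start with every vertex as a root and eliminate the roots in rounds, in the manner of Bor\r{u}vka's algorithm. Each round removes a constant fraction of the roots in expectation, creates congestion $O(\log m)$, and then removes that congestion.

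\smallskip\noindent\textbf{Outline.}
Section~\ref{sec:prelim} fixes notation and states the tools we use. Section~\ref{sec:convert} converts forests into arborescences, and Section~\ref{sec:decongest} removes congestion. Section~\ref{sec:main} contains the packing algorithm and its consequences.

\section{Preliminaries}\label{sec:prelim}

Graphs have no loops. In a rooted digraph we delete all edges that enter the root, and we write $U=V\setminus\{r\}$. The numbers of edges entering and leaving a vertex set $X$ are $d^-_G(X)$ and $d^+_G(X)$, and $G[X]$ is the subgraph induced by $X$. We omit the subscript when it is clear. A nonempty set $X\subseteq U$ is \emph{deficient} if $d^-(X)<k$. The digraph is \emph{$k$-regular} if $d^-(v)=k$ for all $v\in U$; out-degrees are unrestricted.

For a vertex set $R$ containing $r$, the digraph $G/R$ is obtained by deleting all edges with head in $R$ and merging $R$ into a single root. Subsets of $V\setminus R$ have the same incoming edges in $G$ and in $G/R$. Viewed in $G$, an arborescence of $G/R$ consists of vertex-disjoint trees that cover $V$, one rooted at each vertex of $R$.

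A \emph{forest partition} of a set $W\subseteq U$ is a partition of the edges of $G[W]$ into $k$ possibly empty sets, each of which is a forest when directions are ignored. Two edges with the same endpoints count as a cycle.

\begin{lemma}\label{lem:count}
If $G$ is $k$-regular and $U$ has a forest partition, then $G$ is $k$-rooted.
\end{lemma}
\begin{proof}
For nonempty $X\subseteq U$ we have $d^-(X)=k|X|-|E(G[X])|\ge k|X|-k(|X|-1)=k$.
\end{proof}

The symbol $m$ always denotes the number of edges of the original input. We assume $m\ge 2$ and that the input has no isolated vertices. Every graph we construct has $O(m)$ vertices. ``With high probability'' means with probability at least $1-m^{-c}$, for a constant $c$ of our choice. Our main algorithm uses three known tools.

\emph{Maximum flow.}
Let $\emptyset\ne T\subseteq W\subseteq U$. A \emph{$(W,T)$-flow} is a family of edge-disjoint paths that start outside $W$, end in $T$, and have all inner vertices in $W\setminus T$. A \emph{$(W,T)$-cut} is a set $Y$ with $T\subseteq Y\subseteq W$, and its value is $d^-(Y)$. By Menger's theorem, the maximum number of paths equals the minimum value of a cut. For a maximum flow and any minimum cut $Y$, every edge entering $Y$ lies on one of the paths, and no path leaves $Y$. Both objects are found by one unit-capacity maximum flow computation on the edges with head in $W$. On $M$ edges this takes $M^{1+o(1)}$ time~\cite{CKLPPS22,BCKLPPSS23}.

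\emph{Dynamic trees}~\cite{ST83}.
A forest on $n$ vertices can be maintained under edge insertions and deletions in $O(\log n)$ amortized time per operation. Within this time one can also test whether two vertices are connected, find their distance, or find the $i$-th vertex on the path between them.

\emph{Cut counting}~\cite{KS96}.
An undirected $k$-edge-connected graph on $n$ vertices has at most $n^{2j}$ cuts with at most $jk$ edges, for every integer $j\ge1$.

\section{From forests to arborescences}\label{sec:convert}

In this section $G$ is a $k$-regular digraph on $n$ vertices, given with a forest partition $F_1,\dots,F_k$ of $U$. We first show how to remove one vertex while keeping a forest partition. We then use this subroutine to construct a packing.

\subsection{Splitting off a vertex}

\begin{definition}
Let $z\in U$ have $d^+(z)\le k$. To \emph{split off} $z$, we pair each outgoing edge $(z,w)$ with its own incoming edge $(u,z)$, where $u\neq w$, and add a new edge $(u,w)$ for each pair. Then we delete $z$ and all its edges.
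\end{definition}

Exactly $k-d^+(z)$ incoming edges of $z$ are unpaired. The result is again $k$-regular, and no out-degree increases.

Fix $z$ and two forests $F,F'$ of the partition. Suppose that $e\in F$ joins $z$ to $a$ and that $e'\in F'$ joins $z$ to $a'$, in either direction. We call $e$ and $e'$ \emph{twins} if $a$ and $a'$ are connected both in $F-z$ and in $F'-z$. This includes the case $a=a'$. Different edges of a forest at $z$ lead to different components of that forest minus $z$. Hence the twins form a matching between the edges of $F$ at $z$ and those of $F'$ at $z$.

The next lemma is the symmetric exchange property of matroids~\cite{Bru69}, in a form that tracks the edges at $z$.

\begin{lemma}\label{lem:exchange}
The following operations keep $F$ and $F'$ forests.
\begin{enumerate}
\item[(a)] Two twins can be swapped.
\item[(b)] An edge $e\in F$ at $z$ without a twin in $F'$ can be moved to $F'$, while at most one edge, which is not incident to $z$, is moved from $F'$ to $F$.
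\end{enumerate}
\end{lemma}
\begin{proof}
Let $e\in F$ join $z$ to $a$, and let $K$ be the component of $F-z$ containing $a$. Then $K$ is also a component of $F-e$. So $F-e+f$ is a forest for every edge $f$ with exactly one end in $K$. A twin of $e$ is such an edge, and (a) follows by symmetry.

For (b), if $F'+e$ is a forest we simply move $e$. Otherwise its unique cycle consists of $e$, a path $P$ in $F'-z$ from $a$ to some $a'$, and an edge of $F'$ between $a'$ and $z$. The last edge is not a twin of $e$, so $a'\notin K$. Therefore $P$ contains an edge $f$ with exactly one end in $K$. Both $F-e+f$ and $F'+e-f$ are forests.
\end{proof}

We refer to operation (b) as \emph{pushing} $e$ to $F'$.

\begin{lemma}\label{lem:balance}
If $d^+(z)\le k$, then $O(k)$ swaps and pushes produce a forest partition in which each forest has at most one incoming and at most one outgoing edge at $z$.
\end{lemma}
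\begin{proof}
The forests contain at most $k$ incoming and at most $k$ outgoing edges at $z$ in total.

Suppose first that a forest $F$ has at least three edges at $z$. Then some forest $F'$ has at most one. Of any two edges of $F$ at $z$, at least one has no twin in $F'$, and we push it to $F'$. After at most $2k$ such pushes every forest has at most two edges at $z$.

Now call a forest \emph{bad} if it has two edges at $z$ of the same direction. Let $F$ be bad, say with two incoming edges; the other case is symmetric. Some forest $F'$ has no incoming edge at $z$. If an edge of $F$ at $z$ has a twin in $F'$, we swap the two. Otherwise we push one edge of $F$ at $z$ to $F'$. If, after this push, $F'$ has two outgoing edges at $z$, then one of them has no twin in $F$, because $F$ has only one edge left at $z$. We push that edge to $F$.

In all cases both $F$ and $F'$ end up with at most one edge of each direction at $z$. So at most two operations reduce the number of bad forests.
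\end{proof}

\begin{lemma}\label{lem:split}
Let the forests be stored as dynamic trees, and let $d^+(z)\le k$. In $O(k\log^2 n)$ amortized time we can split off $z$ and obtain a forest partition of $U\setminus\{z\}$ in the resulting digraph.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:balance}. Since $d^-(z)=k$, the number of forests without an incoming edge at $z$ equals the number of edges from $r$ to $z$. Assign one of these edges to each such forest. Now every forest has its own incoming edge of $z$. We pair it with the outgoing edge of $z$ in that forest, if there is one.

If a pair $(u,z),(z,w)$ has $u\ne r$, it is a path in its forest. Thus $u\ne w$, and replacing the path by $(u,w)$ leaves a forest. If $u=r$, the new edge is incident to the root and needs no forest. All other edges at $z$ are deleted.

For the running time, we first cut the edges at $z$ out of the dynamic trees and keep them in lists, one per forest. We group the forests by the cases in the proof of Lemma~\ref{lem:balance}, so that each pair $F,F'$ is found in constant time. Each step tests $O(1)$ pairs of edges for being twins, with two connectivity queries per pair. A push may also need the edge $f$ on the path $P$. One end of $P$ is in $K$ and the other is not, so binary search on $P$ finds $f$ with $O(\log n)$ dynamic tree operations.
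\end{proof}

\subsection{Computing the arborescences from a forest partition}

The following lemma undoes a splitting.

\begin{lemma}\label{lem:lift}
Let $G'$ arise from $G$ by splitting off $z$. A packing of size $k$ in $G'$, stored as dynamic trees, can be turned into a packing of size $k$ in $G$ in $O(k\log n)$ amortized time.
\end{lemma}
\begin{proof}
Consider an arborescence $A$ of the packing that contains new edges. Among them choose an edge $(u,w)$ whose tail has minimum depth in $A$. Replace each new edge of $A$ by the outgoing edge of $z$ in its pair, and add the incoming edge $(u,z)$ of the chosen pair.

By the choice of $u$, the path in $A$ from $r$ to $u$ contains no new edge. Hence $z$ is now reachable from $r$. Any other vertex either keeps its old path, or is reached through $z$ and the part of its old path after the last new edge. Every vertex of $U$ has one incoming edge, so we have an arborescence of $G$.

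These arborescences use edges of different pairs, so they are edge-disjoint. Each uses exactly one of the $k$ incoming edges of $z$. We give one of the remaining incoming edges to each arborescence without new edges, which makes $z$ a leaf there. In total we perform $O(k)$ depth queries and updates.
\end{proof}

\begin{theorem}\label{th:convert}
Given a $k$-regular digraph on $n$ vertices and a forest partition of $U$, a packing of size $k$ can be computed deterministically in $O(kn\log^2 n)$ time. The packing contains every edge.
\end{theorem}
\begin{proof}
A $k$-regular digraph has $k|U|$ edges. So as long as $U\neq\emptyset$, some $z\in U$ has $d^+(z)\le k$, and we split it off by Lemma~\ref{lem:split}. Out-degrees never increase, so a list of such vertices is maintained in $O(k)$ time per step. When only $r$ is left, we take $k$ empty arborescences and undo the splittings in reverse order by Lemma~\ref{lem:lift}. The packing has $k|U|$ edges, which is all of them.
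\end{proof}

In a $k$-rooted digraph, Gabow's algorithm~\cite{Gab95} finds in $O(km\log n)$ time a $k$-regular spanning subgraph, together with a partition of its edges into $k$ undirected spanning trees. Deleting $r$ from these trees gives a forest partition.

\begin{corollary}\label{cor:det}
A packing of size $k$ in a $k$-rooted digraph can be computed deterministically in $O(km\log n+kn\log^2 n)$ time.
\end{corollary}

\section{Removing congestion}\label{sec:decongest}

In this section we turn $k$ arborescences of small congestion in a $k$-regular digraph into a packing. We need two subroutines. The first finds a few vertices that meet all sparse cuts. The second adds a batch of vertices to a forest partition.

\subsection{Hitting the sparse cuts}

Let $H$ be a $k$-regular digraph on $n$ vertices with a forest partition of $U$, and let $1\le\nu\le n$ be an integer. We look for a small set $Z$ that meets every $Y\subseteq U$ with $d_H^-(Y)<k|Y|/\nu$.

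We give each vertex a \emph{demand} of $k/\nu$. When a vertex is split off, its demand is passed backwards along its unpaired incoming edges. In the following procedure, degrees refer to the current digraph, $U'$ is its set of non-root vertices, and $c$ is a sufficiently large constant.

\begin{routine}{Procedure Hit$(H,\nu)$}
The procedure works on a copy of $H$ and of its forest partition.
\begin{enumerate}\itemsep0pt
\item Set $b(v)=k/\nu$ for all $v\in U$.
\item While some $z\in U'$ has $d^+(z)+b(z)\le k$, split off $z$ by Lemma~\ref{lem:split}. Distribute $b(z)$ over the $k-d^+(z)$ unpaired incoming edges of $z$, at most $1$ to each. Add the share of each edge to the demand of its tail, or discard the share if the tail is $r$.
\item For each remaining $v\in U'$ let $\mu(v)=d^+(v)-k+2b(v)$.
\item Put each $v\in U'$ into $Z$ independently with probability $\min\{1,\,c\,\mu(v)\ln m/k\}$. Return $Z$.
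\end{enumerate}
\end{routine}

We distribute demand greedily, so all demands are multiples of $1/\nu$. After step~2 every $v\in U'$ has $d^+(v)+b(v)>k$, and therefore $\mu(v)>0$. We write $b(X)$ and $\mu(X)$ for sums over $X$.

\begin{lemma}\label{lem:surplus}
For every fixed $Y\subseteq U$, the quantity $d^-(Y\cap U')-b(Y\cap U')$ does not increase during step~2.
\end{lemma}
\begin{proof}
Consider the splitting of $z$. Suppose $z\notin Y$. Then each new edge that enters $Y$ replaces an edge from $z$ into $Y$, and the demand in $Y$ does not decrease.

Suppose $z\in Y$. Among the incoming edges of $z$ with tail outside $Y$, let $p$ be paired and $q$ be unpaired. The set loses these $p+q$ entering edges and gains at most $p$ new ones. At most $q$ units of demand leave it.
\end{proof}

\begin{lemma}\label{lem:hit}
Procedure Hit runs in $O(kn\log^2 n)$ time. With high probability, $|Z|=O((n/\nu)\log m)$, and every $Y\subseteq U\setminus Z$ satisfies $d^-_H(Y)\ge k|Y|/\nu$.
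\end{lemma}
\begin{proof}
No value $d^+(v)+b(v)$ increases during step~2. So we can maintain a list of the vertices that qualify for splitting, and the time bound follows from Lemma~\ref{lem:split}.

From now on, degrees without a subscript refer to the digraph $H'$ left after step~2. It has $k|U'|$ edges, so $\sum_{v\in U'}(d^+(v)-k)\le0$. Thus $\mu(U')\le2b(U')\le 2kn/\nu$. The bound on $|Z|$ follows from a Chernoff bound.

For $X\subseteq U'$ let $d(X)=d^-(X)+d^+(X)$. As $H'$ is $k$-regular,
\[
 d^+(X)-d^-(X)=\sum_{v\in X}\bigl(d^+(v)-k\bigr)=\mu(X)-2b(X),
\]
which we rewrite as
\begin{equation}\label{eq:undirected}
 d(X)-\mu(X)=2\bigl(d^-(X)-b(X)\bigr).
\end{equation}
By Lemmas~\ref{lem:split} and~\ref{lem:count}, $H'$ is $k$-rooted. Its underlying undirected graph is therefore $k$-edge-connected.

Call $X\subseteq U'$ \emph{heavy} if $\mu(X)>d(X)$. A heavy set is nonempty, so $jk\le d(X)<(j+1)k$ for some integer $j\ge1$. It is disjoint from $Z$ with probability at most $\exp(-c\mu(X)\ln m/k)\le m^{-cj}$. By cut counting there are at most $n^{2(j+1)}=m^{O(j)}$ sets for each $j$. For large $c$, a union bound shows that $Z$ meets all heavy sets with high probability.

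Assume that it does, and let $Y\subseteq U\setminus Z$. Then $X=Y\cap U'$ is not heavy, so $d^-(X)-b(X)\ge0$ by~\eqref{eq:undirected}. By Lemma~\ref{lem:surplus}, the initial value $d^-_H(Y)-k|Y|/\nu$ is nonnegative as well.
\end{proof}

\subsection{Extending a forest partition}

Let $G$ be $k$-regular. We store a forest partition by labeling each edge with the index of its forest. Whenever a procedure reports a deficient set, the whole computation stops.

\begin{routine}{Procedure Extend$(W,T)$}
\emph{Input:} sets $T\subseteq W\subseteq U$ and a forest partition of $W\setminus T$.\\
\emph{Output:} a forest partition of $W$, or a deficient set.
\begin{enumerate}\itemsep0pt
\item If $T=\emptyset$, return the given partition.
\item Compute a maximum $(W,T)$-flow and a minimum $(W,T)$-cut $Y$ in $G$.
\item If $|T|=1$, report $Y$ if it is deficient, and otherwise replace $Y$ by $T$.
\item If $|T|>1$, split $T$ into $T_1$ and $T_2$ with sizes differing by at most one. Call Extend$(Y\setminus T_2,T_1)$ and then Extend$(Y,T_2)$.
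\item Let $D$ be obtained from $G$ by reversing the edges of the flow from step~2 and then contracting $V\setminus(W\setminus Y)$ into the root. Apply Theorem~\ref{th:convert} to $D$, using the given partition restricted to $W\setminus Y$. Let $A_1,\dots,A_k$ be the resulting packing.
\item Let $F_1,\dots,F_k$ be the forest partition of $Y$. For each $j$, add to $F_j$ the edges of $A_j$ that belong to $G[W]$. Return the result.
\end{enumerate}
\end{routine}

If $|T|=1$, the partition of $Y$ in step~6 consists of empty forests. The reversal in step~5 only serves to define $D$. The digraph $G$ is never changed.

\begin{lemma}\label{lem:extend}
Procedure Extend is correct, and its set $Y$ satisfies $d^-(Y)\le k|T|$. Apart from its recursive calls, it solves one maximum flow problem on at most $k|W|$ edges and takes $O(k|W|\log^2 m)$ further time.
\end{lemma}
\begin{proof}
The set $T$ is a $(W,T)$-cut, so $d^-(Y)\le d^-(T)\le k|T|$. In particular, if $|T|=1$ and no deficient set is reported, then $T$ is itself a minimum cut. Thus $Y$ is a minimum cut after step~3 in all cases.

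We use induction on $|T|$. The first recursive call needs a forest partition of $Y\setminus T$, which we obtain by restricting the given one. It returns a forest partition of $Y\setminus T_2$, which is what the second call needs. So after step~4 we have a forest partition of $Y$. The labels of the edges of $G[W\setminus Y]$ have not changed.

The flow enters and leaves each vertex of $W\setminus Y$ equally often. Hence reversing it preserves the in-degrees of these vertices, and $D$ is $k$-regular. Up to direction, the edges of $D$ not incident to its root are those of $G[W\setminus Y]$. Therefore Theorem~\ref{th:convert} applies.

Every edge of $G$ that enters $Y$ is reversed, and no edge that leaves $Y$ is reversed. After the reversal, all edges between $Y$ and $W\setminus Y$ thus point into $W\setminus Y$, and so they survive in $D$. It follows that every edge of $G[W]$ lies in exactly one of $G[Y]$ and $D$. The packing contains all edges of $D$, so step~6 returns a partition of the edges of $G[W]$.

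Suppose that its $j$-th part contains an undirected cycle. The cycle does not lie within $Y$, because $F_j$ was a forest. After contracting $Y$, its remaining edges form a nonempty subgraph of $A_j$ in which all degrees are even. This is impossible, as $A_j$ is a tree.

All steps use only the $k|W|$ edges of $G$ with head in $W$. The time bound follows from Theorem~\ref{th:convert}.
\end{proof}

\subsection{Computing a packing from a congested family}

We now add the vertices to the forest partition in batches. The vertices that hit the sparsest cuts come last.

\begin{routine}{Algorithm Decongest$(G,A_1,\dots,A_k)$}
\emph{Input:} a $k$-regular digraph $G$ on $n\ge2$ vertices, and $k$ arborescences with congestion $C$.\\
\emph{Output:} a packing of size $k$, or a deficient set.
\begin{enumerate}\itemsep0pt
\item Let $H$ be the digraph on $V$ that has a separate copy of each edge of each $A_j$. Its forest partition is $A_1-r,\dots,A_k-r$.
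\item Let $L=\lceil\log_2 n\rceil$ and $Z_L=\emptyset$. For $i=L-1,\dots,1$ let $Z_i=Z_{i+1}\cup\mathrm{Hit}(H,2^i)$. Let $Z_0=U$.
\item For $i=1,\dots,L$ call Extend$(U\setminus Z_i,\ Z_{i-1}\setminus Z_i)$ in $G$.
\item Apply Theorem~\ref{th:convert} to $G$ and the resulting forest partition of $U$.
\end{enumerate}
\end{routine}

\begin{theorem}\label{th:decongest}
Algorithm Decongest is always correct. With high probability it solves maximum flow problems with $O(Ckn\log^3 m)$ edges in total and takes $O(Ckn\log^5 m)$ further time.
\end{theorem}
\begin{proof}
The $i$-th call in step~3 needs a forest partition of $U\setminus Z_{i-1}$. For $i=1$ this set is empty, and for $i>1$ the previous call provides the partition. Correctness follows from Lemma~\ref{lem:extend}, whatever sets Hit returns.

The digraph $H$ is $k$-regular, so Lemma~\ref{lem:hit} applies. With high probability, $|Z_i|=O((n/2^i)\log m)$ for all $i$, and for $1\le i\le L$,
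\begin{equation}\label{eq:small}
 \frac{k|Y|}{2^i}\ \le\ d^-_H(Y)\ \le\ C\,d^-_G(Y)\qquad\text{for all } Y\subseteq U\setminus Z_i .
\end{equation}
For $i=L$ the first inequality holds because $H$ is $k$-rooted and $2^L\ge n$. The second inequality is the bound on the congestion.

Consider a call Extend$(W,T)$ in the recursion tree of the $i$-th call in step~3. Its cut $Y$ avoids $Z_i$ and has $d_G^-(Y)\le k|T|$. By~\eqref{eq:small}, $|Y|\le C2^i|T|$. Both children of the call work on subsets of $Y$. The terminal sets at one depth of the tree are disjoint subsets of $Z_{i-1}$. So the sets $W$ at the next depth have total size at most
\[
 2C\,2^i\,|Z_{i-1}|=O(Cn\log m).
\]
The same bound holds trivially at depth zero. There are $O(\log m)$ depths and $O(\log m)$ values of $i$. Hence $\sum|W|=O(Cn\log^3 m)$ over all calls, and Lemma~\ref{lem:extend} gives the stated bounds for step~3. The other steps take $O(kn\log^3 m)$ time.
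\end{proof}

\section{Edge-disjoint arborescences of a digraph}\label{sec:main}

In this section we solve the general problem. We first reduce it to $k$-regular digraphs, and then show how to produce the congested families that Algorithm Decongest needs. The last two subsections give the consequences.

\subsection{Making the digraph $k$-regular}

For $k=1$ a graph search from $r$ solves the problem. A vertex of $U$ with in-degree less than $k$ is a deficient set. So we assume that $k\ge2$ and that all vertices of $U$ have in-degree at least $k$.

Let $s=\lfloor k/2\rfloor$. We use \emph{lanes} of widths $w_1=w_2=s$ and, if $k$ is odd, a third lane of width $w_3=1$. The widths sum to $k$, and none exceeds $k/2$. We build a digraph $G^*$ by doing the following for each $v\in U$.
\begin{enumerate}\itemsep0pt
\item Divide the incoming edges of $v$ into $q=\lceil d^-(v)/s\rceil$ blocks of at most $s$ edges. Redirect the $i$-th block to a new vertex $x_i$.
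\item For each lane $l$ add new vertices $y_{l,1},\dots,y_{l,q}$, and let $y_{l,q+1}$ stand for $v$. For $1\le i\le q$, add $w_l$ parallel edges from $x_i$ to $y_{l,i}$ and $w_l$ parallel edges from $y_{l,i}$ to $y_{l,i+1}$.
\item Each new vertex now has in-degree at most $k$. Raise it to exactly $k$ with parallel edges from $v$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
The digraph $G^*$ is $k$-regular and has $O(m)$ edges. In $O(m)$ time, a packing of size $k$ in $G^*$ yields one in $G$, and a deficient set of $G^*$ yields one of $G$.
\end{lemma}
\begin{proof}
Regularity is clear. We have $s\ge k/3$ and $d_G^-(v)\ge k$, so $q\le4d_G^-(v)/k$. Thus $v$ and its at most $4q$ new vertices have $O(d_G^-(v))$ incoming edges in total.

Take a path in $G^*$ from $r$ to a vertex $v\in V$. Its redirected edges form a walk from $r$ to $v$ in $G$. So the redirected edges of any arborescence of $G^*$ contain an arborescence of $G$, which a graph search finds. This preserves edge-disjointness.

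Let $X^*$ be deficient in $G^*$, and let $X=X^*\cap V$. The new vertices induce an acyclic digraph. If $X$ were empty, some vertex of $X^*$ would therefore receive all its $k$ edges from outside $X^*$. So $X\ne\emptyset$.

Suppose that $k$ edges of $G$ enter $X$. Assign $w_l$ of them to lane $l$, for each $l$. Extend each chosen edge $(u,v)$ in $G^*$ to a path from $u$ through its block vertex and along its lane to $v$. The multiplicities allow these $k$ paths to be edge-disjoint. Each of them enters $X^*$, a contradiction. Hence $X$ is deficient in $G$.
\end{proof}

\subsection{Computing the arborescences}

Let $G$ be $k$-regular with $O(m)$ edges. We maintain a set $R$ of roots with $r\in R$, and a packing $A_1,\dots,A_k$ of $G/R$. Indices are taken modulo $k$. For $v\in V$ let $\rho_j(v)\in R$ be the root of the tree of $A_j$ that contains $v$.

\begin{definition}
The \emph{core} $Q_t$ of a root $t\in R$ is the set of vertices $v$ such that $\rho_j(v)=t$ for more than $k/2$ indices $j$.
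\end{definition}

The cores are disjoint, and $t\in Q_t$. In particular, $r\notin Q_t$ for $t\ne r$. A path that comes to $t$ from outside its core starts at a vertex that belongs to a different root in at least half of the arborescences. We use such paths to attach $t$ to other roots. Let $\ell=\lceil c\log m\rceil$ for a sufficiently large constant $c$.

\begin{routine}{Algorithm Pack$(G)$}
Start with $R=V$ and $k$ empty arborescences. While $R\ne\{r\}$, perform the following round. Then return the packing.
\begin{enumerate}\itemsep0pt
\item For each $t\in R\setminus\{r\}$ compute a maximum $(Q_t,\{t\})$-flow. If it has fewer than $k$ paths, report the minimum cut as a deficient set. Otherwise let $P_{t,1},\dots,P_{t,k}$ be its paths, and let $u_{t,i}$ be the first vertex of $P_{t,i}$.
\item Put each vertex of $R\setminus\{r\}$ into a set $M$ independently with probability $1/2$. Call a pair $(i,j)$ \emph{good for $t$} if $\rho_j(u_{t,i})\notin M$. Let $T$ be the set of all $t\in M$ that have at least $k^2/8$ good pairs. If $T=\emptyset$, end the round.
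\item Choose $\ell$ independent uniform pairs $(\alpha_h,\beta_h)\in\{1,\dots,k\}^2$. For each $j$ let
\[
 E_j=\bigcup_{h=1}^{\ell}\Bigl(A_{j+\beta_h}\cup\bigcup_{t\in T}P_{t,\,j+\alpha_h}\Bigr).
\]
Search $E_j$ from $R\setminus T$ for an arborescence $A'_j$ of $G/(R\setminus T)$. If this fails for some $j$, repeat step~3.
\item Replace $R$ by $R\setminus T$, and replace the packing by Decongest$(G/R,A'_1,\dots,A'_k)$.
\end{enumerate}
\end{routine}

\begin{lemma}\label{lem:congested}
The arborescences $A'_1,\dots,A'_k$ have congestion at most $2\ell$. Each execution of step~3 succeeds with high probability and takes $O(m\log m)$ time.
\end{lemma}
\begin{proof}
All edges of a path $P_{t,i}$ have their heads in $Q_t$. Since the cores are disjoint, all the paths are pairwise edge-disjoint. So are the $A_j$. For fixed $h$, an edge is therefore put into at most two of the sets $E_j$. This proves the bounds on the congestion and on the time.

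Fix $t\in T$ and $j$. The pairs $(j+\alpha_h,j+\beta_h)$ are independent and uniform. With probability at least $1-(7/8)^\ell$, one of them, say $(i',j')$, is good for $t$. Then $E_j$ contains the path of $A_{j'}$ from $\rho_{j'}(u_{t,i'})\in R\setminus M$ to $u_{t,i'}$. It also contains the path $P_{t,i'}$ from there to $t$. Thus $t$ is reachable in $E_j$ from $R\setminus T$.

By a union bound, this holds for all $t$ and $j$ with high probability. Every vertex is reachable from $R$ along $A_{j+\beta_1}\subseteq E_j$. So every vertex is reachable in $E_j$ from $R\setminus T$.
\end{proof}

\begin{lemma}\label{lem:rounds}
With high probability, Algorithm Pack stops after $O(\log m)$ rounds.
\end{lemma}
\begin{proof}
Fix the state after step~1 of a round, and fix $t\in R\setminus\{r\}$. Since $u_{t,i}\notin Q_t$ for all $i$, at least half of the pairs $(i,j)$ have $\rho_j(u_{t,i})\ne t$. Conditioned on $t\in M$, each of these pairs is good with probability at least $1/2$.

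Let $\varphi\in[0,1]$ be the fraction of pairs that are good for $t$, and let $p$ be the conditional probability that $\varphi\ge1/8$. Then
\[
 \tfrac14\le \mathbb E[\varphi\mid t\in M]\le p+\tfrac18(1-p),
\]
so $p\ge1/7$. Hence $t\in T$ with probability at least $1/14$. Each round therefore multiplies the expected size of $R\setminus\{r\}$ by at most $13/14$, and Markov's inequality completes the proof.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{th:main}
Given a digraph with $m$ edges, a root $r$ and an integer $k\ge1$, a Las Vegas algorithm returns either $k$ edge-disjoint arborescences rooted at $r$, or a nonempty set $X$ with $r\notin X$ and $d^-(X)<k$. With high probability it solves unit-capacity maximum flow problems with $O(m\log^5 m)$ edges in total and takes $O(m\log^7 m)$ further time. Its running time is thus $m^{1+o(1)}$ with high probability.
\end{theorem}
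\begin{proof}
By Lemma~\ref{lem:regular} it suffices to run Algorithm Pack on a $k$-regular digraph $G$ with $O(m)$ edges. Each digraph $G/R$ is $k$-regular, and its deficient sets are deficient in $G$. By Theorem~\ref{th:decongest}, every round either reports a deficient set or ends with a packing of size $k$ in $G/R$. When $R=\{r\}$, this is a packing of $G$. So the output is always correct.

In each round, the values $\rho_j(v)$ and the cores are computed in $O(m)$ time. The flow problems of step~1 have $O(m)$ edges in total, because the cores are disjoint. For step~2 we first count, for every vertex $v$, the indices $j$ with $\rho_j(v)\notin M$. The number of good pairs for $t$ is a sum of $k$ such counts, so this step takes $O(m)$ time. Step~3 is covered by Lemma~\ref{lem:congested}.

By Theorem~\ref{th:decongest} with $C=2\ell=O(\log m)$, step~4 solves flow problems with $O(m\log^4 m)$ edges in total and takes $O(m\log^6 m)$ further time. By Lemma~\ref{lem:rounds} there are $O(\log m)$ rounds. Each single flow problem has $O(m)$ edges, so together they are solved in $m^{1+o(1)}$ time.
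\end{proof}

\subsection{Certificates of $k$-edge connectivity}

\begin{corollary}\label{cor:cert}
Each of the following can be computed by a Las Vegas algorithm in $m^{1+o(1)}$ time with high probability.
\begin{enumerate}
\item[(a)] A maximum packing of arborescences with a given root.
\item[(b)] In a $k$-edge-connected digraph, a $k$-edge-connected spanning subgraph with at most $2k(n-1)$ edges.
\item[(c)] In a $k$-edge-connected digraph with given pairs $(s_1,t_1),\dots,(s_k,t_k)$, edge-disjoint paths from $s_i$ to $t_i$ for $1\le i\le k$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), use binary search on $k$. Every arborescence enters every nonempty subset of $U$, so a deficient set rules out a packing of size $k$.

For (b), apply Theorem~\ref{th:main} with the same root to the digraph and to its reverse, and keep the edges of both packings. The first packing has $k$ edges entering any nonempty set that avoids $r$. The second, in the original direction, has $k$ edges entering any proper subset that contains $r$.

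For (c) we use a classical reduction (see~\cite{Shi79}). Add a new root $r$ and one edge $(r,s_i)$ for each $i$. The result is $k$-rooted. In a packing of size $k$, each arborescence contains exactly one of the $k$ new edges. The one that contains the $i$-th new edge contains a path from $s_i$ to $t_i$.
\end{proof}

A $k$-edge-connected digraph has at least $kn$ edges, so the subgraph in (b) is within a factor of two of the smallest possible. If the maximal $k$-edge-connected subgraphs of a digraph are given, applying (b) to each of them yields a spanning subgraph with at most $2k(n-1)$ edges whose maximal $k$-edge-connected subgraphs have the same vertex sets.

\subsection{Forests in undirected graphs}

Let $G$ be an undirected graph with $m$ edges. We show how to partition its edges into $k$ forests or conclude that this is impossible.

First, repeatedly delete a vertex of degree at most $k$. Such a vertex can be added back to any partition by putting its edges into different forests. The remaining graph $G'$ has minimum degree greater than $k$, so it has at most $2m/k$ vertices. If it is empty, we are done.

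Next, orient $G'$ so that all in-degrees are at most $k$. This is the problem of assigning each edge to one of its endpoints, at most $k$ to each vertex, and it is a unit-capacity flow problem with $O(m)$ edges. A forest can be oriented with in-degrees at most one. So if no orientation exists, then no partition exists either.

Finally, add a root $r$ with $k-d^-(v)$ edges to each vertex $v$. The resulting digraph is $k$-regular and has at most $2m$ edges. Apply Theorem~\ref{th:main} to it. If we obtain a deficient set, then $G'$ has no partition into $k$ forests, by Lemma~\ref{lem:count}. Otherwise the $k$ arborescences contain every edge, and deleting $r$ from them gives the partition. Binary search on $k$ proves our last result.

\begin{theorem}\label{th:arb}
The edges of an undirected graph with $m$ edges can be partitioned into the minimum number of forests by a Las Vegas algorithm in $m^{1+o(1)}$ time with high probability.
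\end{theorem}

\end{document}
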